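\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\B}{{\mathcal B}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\V}{{\mathcal V}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\MD}{{\mathcal M}_{\mathrm{Dol}}}
\newcommand{\MB}{{\mathcal M}_{\mathrm{B}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hyb}{\mathrm{hyb}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\ptau}{{}^{\mathfrak p}\tau}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\diag}{diag}

\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
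\newtheorem{condition}{Condition}

\title[$P=W$ over the integers]{Perversity equals weight over the integers for wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $P=W$ with integer coefficients, torsion included, for generic wild character varieties of $\mathrm{GL}_n$. The rank, the genus and the irregular classes, twisted or not, are arbitrary. In particular, the perverse and weight polynomials agree over every field. This extends Szab\'o's theorem on the rational cohomology of the Painlev\'e spaces. The proof attaches to each spectral curve an affinoid in the Berkovich space of the character variety, whose reduction is a product of a torus and braid varieties.
\end{abstract}

\maketitle

\section*{Introduction and statement of main result}

Fix a compact Riemann surface $C$, a non-empty finite subset $D$ and a rank $n$. At each point of $D$ fix an irregular class, possibly twisted, together with residues and parabolic weights. These data determine a moduli space $\MD$ of irregular Higgs bundles, with Hitchin map $h\colon\MD\to\B$, and a wild character variety $\MB$ \cite{Boa,BY}. Non-abelian Hodge theory \cite{BB,Moc1,Moc2} gives a homeomorphism $\psi\colon\MD\to\MB$.

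For a finitely generated abelian group $A$, the Hitchin map defines a perverse Leray filtration $P$ on $H^*(\MD,A)$ \cite{BBD}. Deligne's weight filtration $W$ is also defined on $H^*(\MB,A)$, by work of H.\;Gillet and C.\;Soul\'e \cite{GS}. The same definitions apply to a field $\mathbb F$, and we put
\begin{align*}
PH_{\mathbb F}(q,t)&=\sum_{k,d}\dim\Gr^P_kH^d(\MD,\mathbb F)\,q^kt^d,\\
WH_{\mathbb F}(q,t)&=\sum_{k,d}\dim\Gr^W_{2k}H^d(\MB,\mathbb F)\,q^kt^d .
\end{align*}

The $P=W$ conjecture of M.\;de Cataldo, T.\;Hausel and L.\;Migliorini \cite{dCHM} was proved for closed curves in \cite{MS,HMMS,MSY}. Generic parabolic Higgs bundles are treated in \cite{HMMS}, and generic tame character varieties of all reductive groups by T.\;Su \cite{Su}. The wild version was proposed by T.\;Hausel, M.\;Mereb and M.\;Wong \cite{HMW}. Sz.\;Szab\'o proved that $PH_\Q=WH_\Q$ for the Painlev\'e spaces \cite[Theorem~1]{Sz}; see also \cite{NSz}. These identities concern rational cohomology. Their proofs in higher rank use the decomposition theorem and hard Lefschetz theorems, which fail in general over $\Z$. Our main result holds with arbitrary coefficients and for all irregular classes.

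\begin{theorem}\label{thm:PW}
Assume that the formal monodromy is generic (Condition~\ref{cond:mu}). Let $A$ be any finitely generated abelian group.
\begin{enumerate}
\item If the residues are generic (Condition~\ref{cond:nu}), then for all $k$ and $d$
\begin{equation}\label{eq:PW}
P_kH^d(\MD,A)=\psi^*W_{2k}H^d(\MB,A)=\psi^*W_{2k+1}H^d(\MB,A).
\end{equation}
\item For arbitrary residues, \eqref{eq:PW} holds if $\psi^*$ is replaced by the isomorphism obtained by perturbing the real parts of the residues, applying $\psi^*$, and specializing.
\end{enumerate}
In both cases $PH_{\mathbb F}(q,t)=WH_{\mathbb F}(q,t)$ for every field $\mathbb F$.
\end{theorem}

It follows that the perverse filtration on $H^*(\MD,\Z)$ is multiplicative. Torsion appears already in the Painlev\'e case $III(D8)$. There $\MD$ is the complement of a fiber of type $D_8^{(1)}$ in a rational elliptic surface \cite{Sz}, so $H_1(\MD,\Z)\cong E_8/D_8=\Z/2$. The common polynomial is $1+qt+qt^2+q^2t^2$ in characteristic $2$, and $1+q^2t^2$ otherwise. We do not treat special formal monodromy. In (2) we do not prove that the isomorphism coincides with $\psi^*$; this would follow from continuity of $\psi$ in the residues.

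We deduce Theorem~\ref{thm:PW} from a description of the limits of all Hitchin fibers, singular ones included. The map $\psi$ is the first member of a family of homeomorphisms $\psi_R\colon\MD\to X_R$, $R\geq2$, onto wild character varieties. As $R\to\infty$ the $X_R$ degenerate to a Berkovich space $X^{\an}$. Let $2r$ be the dimension of $\MB$, and let $g(b)$ be the geometric genus of the spectral curve of $b\in\B$. A \emph{cell} is a variety of the form $\Gm^a\times\A^u$.

\begin{theorem}\label{thm:fibers}
Assume Conditions~\ref{cond:nu} and~\ref{cond:mu} and the normalization \eqref{eq:real}. There is a closed subset $\V\subset X^{\an}\times\B$, proper over both factors, with the following properties.
\begin{enumerate}
\item Its fiber $V_b$ over $b\in\B$ is identified, together with its completed residue fields, with the generic fiber of a smooth affine formal scheme. The special fiber $Y_b$ is decomposed into cells of codimension at most $r-g(b)$.
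\item The graphs of the maps $h\circ\psi_R^{-1}$ converge to $\V$ in the sense of Lemma~\ref{lem:limit}.
\end{enumerate}
\end{theorem}

The bound in (1) is the support condition for perversity, and it does not involve the coefficients.

Several ideas in the proof are borrowed. M.\;Kontsevich and Y.\;Soibelman \cite{KS} proposed that the Berkovich space of $\MB$ should fiber over the Hitchin base. The norms that define $V_b$ are the harmonic maps to buildings of L.\;Katzarkov, A.\;Noll, P.\;Pandit and C.\;Simpson \cite{KNPS}, from whom we also take the use of non-critical paths. For smooth spectral curves, Theorem~\ref{thm:fibers}(1) is a form of the non-abelianization of \cite{GMN}. Braid varieties were proposed as Betti counterparts of singular Hitchin fibers in \cite{STZ}. Our cell decomposition of $\MB$ follows A.\;Mellit \cite{Mel}.

Section~\ref{sec:prep} introduces the moduli spaces and the maps $\psi_R$. Sections~\ref{sec:perverse} and~\ref{sec:weight} describe the two filtrations. Theorem~\ref{thm:fibers} is proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:PW} in Section~\ref{sec:match}.

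\section{Preparatory material}\label{sec:prep}

\subsection{Irregular Higgs bundles}

Put $C^\circ=C\setminus D$, and let $z=e^{-t+\sqrt{-1}\vartheta}$ be a local coordinate at each point of $D$. The local data are indexed by a finite set $J$. To $j\in J$ are attached
\begin{itemize}
\item a point $a_j\in D$ and an integer $m_j\geq1$, with $\sum_{a_j=a}m_j=n$ for each $a\in D$;
\item a polynomial $q_j$ in $z_j^{-1}=z^{-1/m_j}$, without constant term and with $m_j$ distinct Galois conjugates;
\item a residue $\nu_j\in\C$ and a weight $\alpha_j\in\R$.
\end{itemize}
Conjugate polynomials at the same point are taken to be equal. We write $i\sim j$ if $i\neq j$ and $(a_i,q_i)=(a_j,q_j)$.

We consider filtered Higgs bundles $(E,\theta)$ which near $D$ are sums, over the distinct $q_j$, of direct images from the $z_j$-disc of parabolic Higgs bundles with $\theta-dq_j$ logarithmic. The graded pieces are lines with residue $\nu_j$ and weight $\alpha_j$, where weight $\alpha_j$ means growth $|z_j|^{\alpha_j}$. Let $\MD$ be the moduli space of stable such objects of degree $0$. We assume it non-empty, so that $\sum\nu_j=0$. The characteristic polynomial of $\theta$ lies in an affine space $\B$. Near $D$ its roots are the conjugates of the forms $dq_j+\nu_j\,dz_j/z_j+\text{holomorphic}$.

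Condition~\ref{cond:mu} below excludes strictly semistable objects. Hence $h$ is proper and $\MD$ is smooth, and under small variations of $\nu$ these spaces form a smooth algebraic family with proper Hitchin map; see \cite{Yok} and the spectral description in \cite[\S8]{KS}.

\begin{condition}\label{cond:nu}
No sum of the $\nu_j$ over a proper non-empty subset of $J$ vanishes, and $\nu_i\neq\nu_j$ whenever $i\sim j$.
\end{condition}

We assume this until Subsection~\ref{ssec:special}. Let $\Sigma_b$ be the spectral curve of $b$ in $T^*C^\circ$, completed by one smooth point for each $j$. It is reduced, and it is irreducible by the residue theorem. So $\MD$ is the relative compactified Jacobian of the curves $\Sigma_b$. It is connected, and it depends on the weights only through $\sum\alpha_j$.

\subsection{Stokes data}

A direction at a point of $D$ is a \emph{Stokes direction} if, for two distinct determinations $q,q'$ of the $q_j$, the leading term of $q-q'$ is imaginary along it. Suppose that the eigenvalues $\mu_j$ of the formal monodromy satisfy $\mu_i\ne\mu_j$ for $i\sim j$, and order the indices belonging to each $q_j$. The eigenlines then refine the Stokes filtrations to complete flags. A Stokes local system thus amounts to the following data (cf.\ \cite{STWZ}).
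\begin{itemize}
\item A local system $V$ of rank $n$ on $C^\circ$.
\item A flat complete flag $F_\bullet$ on each sector between consecutive Stokes directions, with the most rapidly decaying solutions first. The relative position of adjacent flags is the permutation relating the two orders of dominance.
\end{itemize}
The graded lines form a rank one local system on each punctured $z_j$-disc, and $\mu_j$ is its monodromy. The point $\mu=(\mu_j)$ lies in $\T=\{\prod\mu_j=\pm1\}$, the sign being determined by the irregular classes. The space $\MB$ is the moduli space for
\begin{equation}\label{eq:mu}
\mu_j=\exp\bigl(-2\pi\sqrt{-1}\,\alpha_j+4\pi\im\nu_j\bigr).
\end{equation}

If no proper subproduct of the $\mu_j$ equals $\pm1$, then every Stokes local system is irreducible. Over this locus the moduli spaces form a smooth affine family $\pi\colon\mathcal X\to\T$ \cite{Boa,BY}. In Lemma~\ref{lem:cells} we shrink the locus to a set $\T^1$, defined by finitely many conditions $\mu^\kappa\neq\pm1$ with $\kappa$ a non-constant character. Let $\T^\circ\subset\T^1$ be a dense Zariski open subset over which $\mathcal X$ has a relative normal crossing compactification.

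\begin{condition}\label{cond:mu}
The point \eqref{eq:mu} lies in $\T^\circ$.
\end{condition}

\subsection{Harmonic bundles}

A harmonic metric on $(E,\theta)$, with Chern connection $\nabla^u$, defines flat connections
$$\nabla^\zeta=\nabla^u+\zeta\theta+\zeta^{-1}\theta^\dagger,\qquad\zeta\in\C^\times .$$
Their Stokes filtrations are given by the growth of flat sections. We use two results of T.\;Mochizuki, which extend \cite{Sim,BB}.
\begin{itemize}
\item[(H1)] \cite[Theorem~1.1]{Moc2} Every point of $\MD$ has a harmonic metric with the prescribed weights, unique up to a constant. The formal monodromy of $\nabla^\zeta$ has eigenvalues $\exp(-2\pi\sqrt{-1}(\alpha_j+\zeta\nu_j-\zeta^{-1}\bar\nu_j))$. If these lie in $\T^1$, then taking Stokes data is a bijection onto the corresponding wild character variety.
\item[(H2)] \cite[\S7.2]{Moc1} Let $h(E,\theta)$ stay in a compact set. Then, uniformly and independently of the weights, $\theta$ is bounded on compact subsets of $C^\circ$. Near $D$, unit eigenvectors for two different eigenvalues have scalar product $O(e^{-ct})$. It is $O(e^{-c|q-q'|})$ if the polar parts $q,q'$ differ.
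\end{itemize}
By (H2) and Hitchin's equation, the curvature of $\nabla^u$ is $O(e^{-ct})$ in the coordinates $(t,\vartheta)$. By (H2) and elliptic regularity, $\theta^\dagger$ and $\nabla^u$ preserve the eigenlines of $\theta$ up to $O(e^{-ct})$.

For $R\geq2$ write $R=\zeta+\zeta^{-1}$ with $\zeta\geq1$, and give the points of $\MD$ the weights $\alpha_j-(\zeta-\zeta^{-1})\re\nu_j$. Their sum does not depend on $R$. The connection $\nabla^\zeta$ then has formal monodromy
$$\mu_j(R)=\exp\bigl(-2\pi\sqrt{-1}\,\alpha_j+2\pi R\im\nu_j\bigr).$$
Whether $\mu(R)^\kappa=\pm1$ does not depend on $R$, so $\mu(R)\in\T^1$. Let $X_R=\pi^{-1}(\mu(R))$, and let $\psi_R\colon\MD\to X_R$ be the bijection of (H1). Thus $\psi_2=\psi$.

\begin{lem}\label{lem:cont}
The maps $\psi_R$ are homeomorphisms and depend continuously on $R$. They also vary continuously when $\theta$ is replaced by $e^{\sqrt{-1}\varphi}\theta$ with $\varphi$ small.
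\end{lem}

\begin{proof}
Take a convergent sequence of points of $\MD$ and of weights. By (H2) and Uhlenbeck compactness, a subsequence of the harmonic bundles converges on compact subsets of $C^\circ$. Since the curvature is uniformly $O(e^{-ct})$, the eigenlines have holomorphic generators of norm $|z_j|^{\alpha_j}(1+O(e^{-ct}))$, and these converge along a further subsequence. So the limit is the limiting Higgs bundle with the limiting weights. By uniqueness in (H1), the harmonic bundle depends continuously on the point and the weights.

Along a ray in a non-Stokes direction, $\nabla^\zeta$ is diagonal up to a uniformly integrable error. By Levinson's theorem its Stokes filtration depends continuously on the harmonic bundle and on $\zeta$, for $\zeta$ near $[1,\infty)$. This gives all continuity statements. A continuous bijection of connected manifolds is a homeomorphism.
\end{proof}

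A small rotation of $\theta$ does not change $P$, and it keeps $\mu$ in $\T^\circ$, where $W$ is locally constant. In proving Theorem~\ref{thm:PW}(1) we may therefore assume that
\begin{equation}\label{eq:real}
\re\nu_i\neq\re\nu_j\quad\text{whenever }i\sim j .
\end{equation}
We order such indices by $\re\nu_j$. The complete flags are then the filtrations by growth.

Let $\theta_1,\dots,\theta_n$ be the local roots of $b$, and put $f_j=-\re\int\theta_j$. A point of $C^\circ$ is a \emph{turning point} if two roots coincide there, and is \emph{ordinary} otherwise. A piecewise smooth path through ordinary points is \emph{monotone} if, for a suitable numbering, $f_1'<\dots<f_n'$ along it. A \emph{monotone ray} is a monotone path that ends by running radially into a point of $D$, in a non-Stokes direction. A compact monotone path or a monotone ray for $b$ is also one for all nearby points of $\B$.

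\begin{lem}\label{lem:WKB}
The following hold for large $R$, uniformly for all Higgs bundles over a neighbourhood of $b$.
\begin{enumerate}
\item The parallel transport of $\nabla^\zeta$ along a monotone path from $z$ to $z'$ has singular values $\exp\bigl(R(f_j(z')-f_j(z))+O(1)\bigr)$.
\item Along a monotone ray, if $s$ is a flat generator of $\det F_j$, then $\log|s|-R(f_1+\dots+f_j)$ has oscillation $O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
In a suitable frame of unit eigenvectors of $\theta$, flat sections solve $s'=(\diag(\phi_j)+e)s$. Here $\re\phi_j=Rf_j'$, and the matrix $e$ is bounded and $O(e^{-ct})$. The gaps $\re(\phi_{j+1}-\phi_j)$ are at least $cR$. Levinson's integral equation gives a fundamental matrix $(1+O(1/R))\diag(\exp\int(\phi_j+e_{jj}))$, and both claims follow.
\end{proof}

\subsection{The non-archimedean limit}

Fix a non-principal ultrafilter $\omega$ on the set $I$ of integers $R\geq2$. Let $\O$ be the ring of complex sequences $(c_R)$ with $|c_R|^{1/R}$ bounded. Its quotient $K$ by the kernel of the seminorm $\lim_\omega|c_R|^{1/R}$ is Robinson's field \cite{Rob}. It is complete, non-archimedean and algebraically closed. The elements $\varpi^a=(e^{-aR})$ have absolute value $e^{-a}$, and $\C\subset K$ is trivially valued. We write $K^\circ$ for the valuation ring.

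The sequence $\mu(R)$ is an $\O$-point of $\T^1$. Its image in $\T^1(K)$ lies in $\T^\circ$. Indeed, a regular function on $\T$ that does not vanish at $\mu(2)$ gives a non-zero finite sum $\sum c_ae^{aR}$. Let $X$ be the pull-back of $\mathcal X$ to $\O$, and let $X^{\an}$ be the Berkovich space of $X_K$. As in \cite{Ber2,FG}, we form the hybrid space
$$X^{\hyb}=X^{\an}\sqcup\bigsqcup_{R\in I}X_R .$$
It has the coarsest topology in which, for each regular function $f$ on $X$, the function equal to $|f|$ on $X^{\an}$ and to $|f|^{1/R}$ on $X_R$ is continuous. It is Hausdorff and maps to the subspace $\bar I=I\cup\{\omega\}$ of the Stone--\v Cech compactification.

\section{Perverse Leray filtration}\label{sec:perverse}

We set
$$P_kH^d(\MD,A)=\operatorname{Image}\bigl(H^d(\B,\ptau_{\leq k+r}Rh_*A)\to H^d(\MD,A)\bigr).$$
By \cite[Theorem~4.1.1]{dCM}, which applies to constructible complexes of abelian groups,
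\begin{equation}\label{eq:flag}
P_kH^d(\MD,A)=\Ker\bigl(H^d(\MD,A)\to H^d(h^{-1}(\Lambda),A)\bigr),
\end{equation}
where $\Lambda\subset\B$ is a general affine subspace of codimension $r+k-d+1$.

\begin{prop}\label{prop:Dol}
Let $A=\Z/N$.
\begin{enumerate}
\item Let $U\subset\B$ be open. A class coming from $H^d(U,\ptau_{\leq k+r}Rh_*A)$ and a class coming from $H_c^{4r-d}(U,\ptau_{\leq3r-k-1}Rh_*A)$ have product zero.
\item Let $\mathcal W$ be a bounded below complex of sheaves on $\B$, not necessarily constructible. Suppose that its stalk at every $b$ has no cohomology above degree $k+r-g(b)$. Then every morphism $\mathcal W\to Rh_*A$ factors through $\ptau_{\leq k+r}Rh_*A$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The ring $\Z/N$ is self-injective, so Verdier duality $\mathbb D$ reverses the perverse $t$-structure. The pairing is given by a morphism from $\ptau_{\leq k+r}Rh_*A$ to $\mathbb D(\ptau_{\leq3r-k-1}Rh_*A)[-4r]$. The target lies in perverse degrees $>k+r$, so the morphism vanishes.

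(2) Choose an algebraic Whitney stratification of $\B$ adapted to $Rh_*A$, such that over each stratum $S$ the normalizations of the $\Sigma_b$ form a smooth family. Differentiate the tautological form $y\,dz$ along a non-zero tangent vector of $S$, keeping the point of $C$ fixed. The result is a non-zero $1$-form on the normalization. It is holomorphic over $C^\circ$, where in a local parameter it reads $\dot y\,dz-\dot z\,dy$. It is holomorphic over $D$ because the polar parts are fixed. Hence $\dim S\leq g(b)$ for $b\in S$.

So $\mathcal W|_S$ lies in degrees $\leq k+r-\dim S$. The costalk of $\ptau_{>k+r}Rh_*A$ along $S$ lies in degrees $>k+r-\dim S$. By induction on the strata \cite[\S2.1]{BBD}, every morphism from $\mathcal W$ to $\ptau_{>k+r}Rh_*A$ is zero.
\end{proof}

\section{Weight filtration}\label{sec:weight}

If $\jmath\colon Z\to\bar Z$ is a normal crossing compactification of a smooth variety, then
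\begin{equation}\label{eq:W}
W_{d+l}H^d(Z,A)=\Ker\bigl(H^d(Z,A)\to H^d(\bar Z,\tau_{>l}R\jmath_*A)\bigr).
\end{equation}
This does not depend on $\bar Z$ \cite{GS}.

In the rest of this section $A=\Z/N$, cohomology of varieties over $K$ is \'etale cohomology, and we trivialize Tate twists. For a $K$-analytic space let $\epsilon$ be the morphism from its \'etale site to its underlying topological space, and put $\F^k=R^k\epsilon_*A$. We use the following facts from \cite{Ber1}. The stalk of $\F^k$ at $x$ is the Galois cohomology $H^k(\mathcal H(x),A)$ of the completed residue field. The topological cohomological dimension of a paracompact analytic space is at most its dimension. Analytification preserves \'etale cohomology, with or without compact supports.

Let $L_kH^d$ be the image of $H^d(X^{\an},\tau_{\leq k}R\epsilon_*A)$ in $H^d(X_K,A)$. Define $L_kH^d_c$ in the same way.

\begin{prop}\label{prop:Betti}
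In $H^d(X_K,A)$ we have $W_{2k}=W_{2k+1}\subset L_k$. Moreover, $W_{2k}H^d$ is the annihilator of $L_{2r-k-1}H_c^{4r-d}$.
\end{prop}

\begin{prop}\label{prop:affinoid}
Let $Y$ be a smooth affine complex variety, decomposed into cells of codimension at most $\delta$. Let $\widehat Y_\eta$ be the generic fiber of the formal completion of $Y_{K^\circ}$. Then $H^i(\widehat Y_\eta,\F^k)=0$ for all $k$ and all $i>\delta$.
\end{prop}

Here a \emph{decomposition} is a finite filtration by closed subsets, with the stated successive differences.

\subsection{Cells}

We need two facts. The first is due to V.\;Deodhar \cite{Deo}. Consider chains of complete flags $F^0,\dots,F^l$, with $F^0$ fixed and consecutive flags related by given simple reflections. Prescribe the position of every $F^i$ relative to a fixed flag. These chains, if they exist, form a cell $\Gm^a\times\A^u$. Here $a$ counts the steps where the position is unchanged, and $u$ those where its length increases. If $F^0$ and $F^l$ have the same position, then $a+2u=l$.

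Second, if a torus $H$ acts freely on $\Gm^a\times\A^u$, then the quotient is $\Gm^{a-\dim H}\times\A^u$. Indeed, invertible functions are eigenvectors of $H$, so $H$ acts on $\Gm^a$ through a homomorphism. An element of prime order in its kernel would act freely on $\A^u$, which has Euler characteristic $1$. So $H$ is a subtorus of $\Gm^a$, and a complement gives a slice.

\begin{lem}\label{lem:cells}
For a suitable $\T^1$, every fiber of $\pi$ over $\T^1$ is decomposed into smooth subvarieties $Z$, each of which is the base of a Zariski locally trivial affine bundle whose total space is a cell. The sheaves $R^d\pi_*A$ are locally constant on $\T^1$ and commute with base change.
\end{lem}

\begin{proof}
Choose one of the flags $F^0$, and add to the data a flag opposite to it. This is the affine bundle. Remove small discs around $D$, and cut the remaining surface into a polygon along arcs that end in non-Stokes directions. Prescribe the relative position of the flags at the two ends of each arc.

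On the polygon $V$ is trivial. Normalizing $F^0$ and its opposite leaves the action of the diagonal torus $H$. The boundary carries a closed chain of flags with prescribed consecutive positions, which we refine using reduced words. If we also prescribe all positions relative to $F^0$, the chains form a cell. The possible gluings along an arc form a torsor under the stabilizer of a pair of flags. This split solvable group is a cell, and its torsors over cells are trivial. So each piece of the total family is the quotient of a cell by $H/\Gm$. The pieces form a decomposition because relative positions are semicontinuous.

These cells are defined over $\Z$, so the invertible functions $\mu_j$ on them are monomials up to sign. If the resulting map to $\T$ is not surjective, its image lies in a set $\{\mu^\kappa=\pm1\}$, which we remove. Otherwise it is an \'etale locally trivial fibration whose fibers are disjoint unions of cells. The torus $H/\Gm$ acts freely on irreducible objects, so the quotient has the same form. Hence the $R^d\pi_!A$ are locally constant. The last assertion follows by Poincar\'e duality.
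\end{proof}

On $\T^\circ$ the filtration $W$ consists of local subsystems. These extend to $\T^1$, because $\pi_1(\T^\circ)\to\pi_1(\T^1)$ is onto. So parallel transport from $X_2$ to $X_R$ respects $W$ for all large $R$.

\subsection{Discs and annuli}

\begin{lem}\label{lem:curves}
Let $p\colon S\times E\to S$ be a projection of analytic spaces.
\begin{enumerate}
\item If $E$ is a closed disc, respectively a closed annulus or circle, then $Rp_*\F^k$ equals $\F^k$, respectively $\F^k\oplus\F^{k-1}$.
\item If $E$ is $\A^1$, respectively $\Gm$, then $Rp_!\F^k[1]$ equals $\F^{k-1}$, respectively $\F^k\oplus\F^{k-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to show that these complexes are concentrated in degree $0$. The formulas then follow from the \'etale cohomology of $E$. By base change we may take $S$ to be the spectrum of a complete field $K'$.

(1) Since $E$ has dimension $1$, there are exact sequences
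$$0\to H^1(E,\F^{k-1})\to H^k_{\et}(E,A)\to H^0(E,\F^k)\to0 .$$
The middle term is $H^k(K',A)$ for a disc and $H^k(K',A)\oplus H^{k-1}(K',A)$ for an annulus. Its elements extend to $\A^1$, respectively $\Gm$. Suppose that such a class vanishes at the Gauss point of some radius. It then vanishes on a neighbourhood of that point. The neighbourhood contains a whole circle of nearby radius, and restriction to a circle is injective. So the middle term injects into the stalk at every Gauss point, and the first term is zero.

(2) Take a section of $\F^k$ with compact support. It vanishes at a Gauss point of large radius, so by (1) it vanishes on every large disc or annulus. Thus $H^0_c(E,\F^k)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:affinoid}]
The compact space $\widehat Y_\eta$ is decomposed into the preimages $]Z[$ of the cells under reduction. Let $Z$ have codimension $c$. Its normal bundle is trivial \cite{Swan}. As $Z$ is smooth and affine, its formal neighbourhood in $Y$ is its product with a formal polydisc. So $]Z[$ is a product of circles, closed discs and an open polydisc $\Delta$ of dimension $c$. By Lemma~\ref{lem:curves}(1), $H^i_c(]Z[,\F^k)$ is a sum of groups $H^i_c(\Delta,\F^l)$. These vanish for $i>c$.
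\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Betti}]
Let $\rho$ be the morphism from the \'etale to the Zariski site of $X_K$. Let $N_kH^d$ be the image of $H^d(X_K,\tau_{\leq k}R\rho_*A)$ in $H^d(X_K,A)$. Pulling back to $X^{\an}$ gives $N_k\subset L_k$. By \cite{Voe}, $N_kH^d$ is the image of the motivic cohomology group $H^d(X_K,A(k))$.

We first show that $N_k=W_{2k}=W_{2k+1}$; compare \cite{FHW}. By Lemma~\ref{lem:cells} the motive $M$ of $X_K$ lies in the triangulated category generated by the $\Z(j)$. The Chow weight structure \cite{Bon} gives, for every $i$, a triangle $M_{<i}\to M\to M_{\geq i}$. Its outer terms are built by extensions and summands from motives $\Z(j)[2j+l]$ with $l<i$, respectively $l\geq i$. The image of $H^d(M_{\geq i},A)$ does not depend on the triangle, and equals $W_{d-i}H^d$.

The \'etale cohomology of $\Z(j)[2j+l]$ is $A$, placed in degree $2j+l$. Its cohomology with coefficients in $A(k)$ is the same if $j\leq k$, and is zero otherwise. So the two theories agree in degree $d$ on $M_{\geq d-2k-1}$, which gives $W_{2k+1}\subset N_k$. Motivic cohomology vanishes in degree $d$ on $M_{<d-2k}$, which gives $N_k\subset W_{2k}$.

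For the second claim, consider the complex of Zariski sheaves
$$\mathcal Q\colon\ U\longmapsto R\Gamma_c(U^{\an},\tau_{\leq2r-k-1}R\epsilon_*A)^\vee[-4r].$$
Poincar\'e duality gives a morphism $R\rho_*A\to\mathcal Q$. The annihilator in question is the kernel of the induced map on $H^d$. Since $U^{\an}$ has dimension $2r$, the complex $\mathcal Q$ lies in degrees $>k$. So the morphism factors through $\tau_{>k}R\rho_*A$. It suffices to prove that $\tau_{>k}R\rho_*A\to\mathcal Q$ induces an isomorphism on cohomology with supports in each piece $Z$ of Lemma~\ref{lem:cells}.

Let $c$ be the codimension of $Z$. By Bloch--Ogus theory \cite{BO} and homotopy invariance, $H^i_Z(R^l\rho_*A)=H^{i-c}(Z,R^{l-c}\rho_*A)$ vanishes for $i\neq c$. By Lemma~\ref{lem:curves}(2), $H^i_c(Z^{\an},\F^l)$ vanishes for $i\neq2r-c$. Hence both sides are identified, under $R\Gamma_Z(A)$, with its truncation $\tau_{>k+c}$.
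\end{proof}

\section{Proof of Theorem~\ref{thm:fibers}}\label{sec:proof}

\subsection{Norms attached to a spectral curve}

Let $K'$ be a complete extension of $K$. All norms on $K'$-vector spaces are assumed to have an orthogonal basis. Two norms $\|\cdot\|$, $\|\cdot\|'$ have a common orthogonal basis $(e_j)$, and their \emph{relative position} is the unordered tuple $(\log\|e_j\|'-\log\|e_j\|)_j$.

A \emph{$b$-norm} on a Stokes local system over $K'$ is a continuous family of norms on the fibers $V_z$, $z\in C^\circ$, with two properties.
\begin{itemize}
\item[(a)] Along every monotone path from $z$ to $z'$, the norms at $z$ and $z'$ have relative position $(f_j(z')-f_j(z))_j$.
\item[(b)] Along every monotone ray, if $s$ is a flat generator of $\det F_j$, then $\log\|s\|-(f_1+\dots+f_j)$ is constant.
\end{itemize}
Let $V_b\subset X^{\an}$ be the set of points that carry a $b$-norm over some $K'$, and put $\V=\{(x,b):x\in V_b\}$.

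Let $\sigma\subset C^\circ$ be a set on which the $f_j$ have been chosen. A flat basis is \emph{adapted} on $\sigma$ if it is orthogonal at every point of $\sigma$ and $\|e_j\|=e^{f_j}$ there. Two adapted bases differ by a unit of the algebra
\begin{equation}\label{eq:order}
\bigl\{g:\ |g_{ij}|\leq\inf\nolimits_\sigma e^{f_j-f_i}\bigr\}.
\end{equation}
Let $\G_\sigma$ be the smooth affine $K^\circ$-group scheme of units of this algebra.

\begin{lem}\label{lem:arc}
Up to numbering and scaling, a basis that is orthogonal at both ends of a monotone path is adapted on it. So is, on a monotone ray, a basis that splits the flag and is orthogonal at the initial point. Adapted bases exist near every ordinary point.
\end{lem}

\begin{proof}
Write $e_{\leq j}=e_1\wedge\dots\wedge e_j$ and $e_{>j}=e_{j+1}\wedge\dots\wedge e_n$. By (a), $\log\|e_{\leq j}\|-\sum_{i\leq j}f_i$ is non-decreasing along the path. It has the same value at both ends, so it is constant. On a ray this is (b). Similarly $\log\|e_{>j}\|-\sum_{i>j}f_i$ is non-increasing. The inequality $\|e_{\leq j}\|\|e_{>j}\|\geq\|e_{\leq n}\|$ is an equality at the initial point, and therefore everywhere. So the projections onto $\langle e_1,\dots,e_j\rangle$ have norm at most $1$, and the basis is adapted.

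For the last claim, take a short monotone path through the point. Every nearby point lies on a monotone path with the same ends.
\end{proof}

Thus $\log\|s\|$ is subharmonic for every flat section $s$ of an exterior power of $V$. Near an ordinary point $z$, two adapted bases differ by a matrix whose reduction at $z$ is diagonal, because $f_i-f_j$ has no local maximum. So the reduction $\bar V_z$ of the normed space $V_z$ is canonically a sum of lines indexed by the roots $\theta_j$. A basis adapted on a monotone path starting at $z$ reduces to a basis that is triangular with respect to these lines.

Conversely, suppose that a continuous family of norms has adapted bases near all but finitely many points. Then it satisfies (a). Indeed, along a monotone path avoiding those points, transport in $\Lambda^jV$ is a product of two kinds of matrices: diagonal ones, all with a strictly dominant entry in the same place, and isometries with diagonal reduction. Its norm is therefore the product of the dominant entries. The other paths are handled by continuity. The same argument, run backwards along a ray, shows that (b) need only be checked near $D$.

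\subsection{A subdivision of the curve}

We cut $C^\circ$ into finitely many faces of two kinds. A \emph{triangle} has three monotone sides; one of its corners may be a turning point, and all its other points are ordinary. A \emph{bigon} is bounded by two monotone rays with the same initial point; it lies in a thin sector containing at most one Stokes direction. A side of a face may contain vertices of other faces.

Near a point of $D$, choose closely spaced non-Stokes directions, such that each Stokes direction is the middle of a gap. From a point in the middle of each gap, with $t$ large, draw segments in the directions $\partial_t\pm\varepsilon\partial_\vartheta$. When they reach the two boundary directions, continue radially. For small $\varepsilon$ these are monotone rays, by the leading terms of the $f_i-f_j$ and by \eqref{eq:real}. The resulting bigons fill a punctured neighbourhood.

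Near a turning point use logarithmic polar coordinates. The foliations by level curves of the $f_i-f_j$ converge to foliations invariant under radial translation. So all but finitely many radii are monotone near the point, and every thin sector has monotone cross-cuts. This fills a neighbourhood with thin triangles.

What remains is compact. Cut it by real analytic monotone arcs into small pieces, each lying in a chart where vertical segments are monotone. Vertical cuts divide such a piece into triangles and trapezoids. Cut each trapezoid into vertical strips, so thin that their diagonals are monotone, and draw the diagonals.

On an edge, or on the boundary of a face, each $f_i-f_j$ has exactly one local maximum if it is bounded above, and none otherwise. By the maximum principle, in the Phragm\'en--Lindel\"of form for bigons, this is also its maximum on the face.

\begin{lem}\label{lem:face}
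A $b$-norm has an adapted basis on every closed face. On a bigon the basis splits both flags.
\end{lem}

\begin{proof}
It suffices to find a basis adapted on the boundary. The maximum principle then gives $\|e_j\|\leq e^{f_j}$ inside. It applies to bigons because, by (a), $\log\|e_j\|$ grows at most like a fixed power of $|z|^{-1}$. Since $\|e_1\wedge\dots\wedge e_n\|=e^{\sum f_j}$, the basis is adapted.

On a bigon, the two flags have the same relative position as their reductions at the initial point. Hence an orthonormal basis splits both, and Lemma~\ref{lem:arc} applies.

Consider a triangle with corners $z_0,z_1,z_2$, where $z_0$ is ordinary and $f_j(z_0)=0$. Let $e,e'$ be bases adapted on the sides $\sigma=z_0z_1$ and $\sigma'=z_0z_2$. We are free to change them by $\G_\sigma$ and $\G_{\sigma'}$. We may thus assume that they have the same reduction at $z_0$, so that $e'=eg$ with $g\equiv1$.

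Let $\Psi$ be the set of pairs $(i,j)$ such that $f_i-f_j$ increases along both $\sigma$ and $\sigma'$. It is a partial order; let $U_\Psi$ be the corresponding unipotent group. By Gauss decomposition, $g$ is an element of $\G_\sigma$ times an integral unipotent matrix supported on the pairs increasing along $\sigma$. The latter is an element of $U_\Psi$ times an element of $\G_{\sigma'}$. So we may assume that $g\in U_\Psi$.

Rescale $e$ to be orthonormal at $z_1$ and $e'$ to be orthonormal at $z_2$. Then $g$ becomes a matrix $m$ with $|m_{ij}|=|g_{ij}|e^{f_i(z_1)-f_j(z_2)}$. By (a) on the third side, the numbers $|m_{jj}|$ are the singular values of $m$. So a largest diagonal entry is a largest entry, and we use it as a pivot to clear its row and column. This requires only integral operations in $U_\Psi$ and does not change the diagonal. By induction $m=u\diag(m_{jj})u'$, with $u,u'\in U_\Psi$ integral. Scaling back gives $g\in\G_\sigma\G_{\sigma'}$. Hence one basis is adapted on both $\sigma$ and $\sigma'$. By Lemma~\ref{lem:arc} it is adapted on the third side too.
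\end{proof}

\begin{lem}\label{lem:unique}
Two $b$-norms on the same Stokes local system are proportional.
\end{lem}

\begin{proof}
Let $u(z)$ be the logarithm of the norm of the identity, from the first norm to the second. On a bigon, two bases that split both flags differ only in entries $(i,j)$ for which $f_i-f_j$ is bounded above. So $u$ is bounded. Near an ordinary point, $u=\max(\log|g_{ij}|+f_i-f_j)$, where $g$ relates two adapted bases. So $u$ is subharmonic, hence constant, and we scale to make it $0$.

The terms with $i\neq j$ are then negative everywhere. Thus the reduction of the identity is diagonal and non-zero. The set of roots $\theta_j$ on whose line it is non-zero is open and closed in the part of $\Sigma_b$ over the ordinary points. As $\Sigma_b$ is irreducible, the reduction is invertible. So the identity is an isometry.
\end{proof}

\subsection{The formal model}

Let $\sigma$ run through the vertices, edges and faces of the subdivision; the points of $D$ are not vertices. The group $\G_\sigma$ is the isometry group of the model norms $\max_j|x_j|e^{f_j(z)}$, $z\in\sigma$. Different choices of the $f_j$ are related by monomial matrices with entries $\varpi^a$. So for $\sigma'\subset\sigma$ a $\G_\sigma$-torsor induces a $\G_{\sigma'}$-torsor. Let $\mathfrak Y^+$ be the algebraic stack over $K^\circ$ of compatible systems of such torsors.

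On the generic fiber, a point of $\mathfrak Y^+$ gives a local system with a flag along each infinite edge, that is, a Stokes local system. For non-compact $\sigma$ the group $\G_\sigma$ is triangular. So the formal monodromies, multiplied by $\varpi^{2\pi\im\nu_j}$, are invertible functions on $\mathfrak Y^+$. Let $\mathfrak Y$ be the substack where they equal $e^{-2\pi\sqrt{-1}\alpha_j}$.

The points of $\mathfrak Y$ over $K'^\circ$ are exactly the Stokes local systems in $X(K')$ equipped with a $b$-norm. One direction is Lemma~\ref{lem:face}. For the other, the torsors are trivial, so they define a continuous family of norms with an adapted basis on each face. Each $f_i-f_j$ is strictly monotone on an edge $\sigma$, so an element of $\G_\sigma$ is an isometry near every interior point of $\sigma$. The converse statement after Lemma~\ref{lem:arc} therefore applies.

For a vertex $v$, let $d_v$ be the order of the discrimin of $b$ at $v$, and let $c_v$ be the number of branches of $\Sigma_b$ over $v$. Put $2\delta_v=d_v+c_v-n$ and $\delta=\sum_v\delta_v$.

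\begin{lem}\label{lem:model}
The stack $\mathfrak Y$ is smooth along its special fiber. The latter is the base change of $Y_b\times B\Gm$, where $Y_b=\Gm^{2g(b)}\times\prod_vY_v$. Each $Y_v$ is a smooth affine complex variety of dimension $2\delta_v$, decomposed into cells of codimension at most $\delta_v$.
\end{lem}

\begin{proof}
\emph{The special fiber.} Let $\sigma$ be an edge or a face. Reduce the algebra \eqref{eq:order} modulo the maximal ideal, and map it to the matrix algebras at the vertices of $\sigma$. The generator indexed by $(i,j)$, with $i\neq j$, survives at exactly one vertex: the one where $f_i-f_j$ is maximal. So the reduction of $\G_\sigma$ is the fiber product, over the diagonal torus $H$, of subgroups $B_{v,\sigma}\subset\mathrm{GL}_n$, one for each vertex $v$ of $\sigma$. For an edge, $B_{v,\sigma}$ is the Borel subgroup given by the order of the $f_j-f_j(v)$ along it. For a face, it is the intersection of the Borel subgroups of its two edges at $v$, by uniqueness of the local maximum.

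Let $\Sigma^\circ$ be the part of $\Sigma_b$ over the complement of the vertices in $C^\circ$. The special fiber of $\mathfrak Y^+$ therefore classifies the following data.
\begin{itemize}
\item For every $v$, an $n$-dimensional vector space with a closed chain of flags, one for each edge at $v$, in prescribed consecutive positions.
\item A rank one local system on $\Sigma^\circ$, identified around each $v$ with the one formed by the graded lines of these flags.
\end{itemize}

\emph{The chain at a vertex.} Let $z$ be a coordinate centred at $v$, and put $\Phi_j=-\int_v^z\theta_j$. In each corner at $v$, two of the functions $\re\Phi_j$ cross at most once. At a turning point this holds because the corners are thin. At an ordinary point a double crossing would make $v$ a local extremum of $f_i-f_j$ on the boundary of the face but not on the face. So the type of the chain is the positive braid traced by the $\Phi_j$ around $v$.

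Write $\Phi_j=z\cdot(\Phi_j/z)$. Then this braid is the full twist times the braid $\beta$ of the bounded functions $\Phi_j/z$. After a generic rotation of $z$, the braid $\beta$ is positive, and its length is $d_v$. Spaces of chains depend only on the positive braid \cite{Del}. Normalize the two opposite flags related by the first half twist. What remains is a chain of type $\beta$ that ends at one fixed flag and begins at a flag opposite to the other. Such chains form a principal open subset $U_v\subset\A^{d_v}$, on which $H$ acts. Deodhar's cells in $U_v$ are $\Gm^{d_v-2u}\times\A^u$, of codimension $u$.

Now trivialize the graded line at one point of each of the $c_v$ circles over $v$. An element of $H$ that fixes the chain and these trivializations acts trivially on all graded lines, so it is trivial. Hence $Y_v=(U_v\times\Gm^{c_v})/H$ is smooth and affine of dimension $2\delta_v$. Its cells are $\Gm^{2\delta_v-2u}\times\A^u$, which forces $u\leq\delta_v$.

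\emph{Gluing.} The surface $\Sigma^\circ$ is connected of genus $g(b)$. The boundary monodromies of a rank one local system on it satisfy a single relation, and those around each $v$ have product $\pm1$. Local systems with given boundary monodromies form a torus $\Gm^{2g(b)}$. The identifications around $v$ are the trivializations just introduced. So the special fiber of $\mathfrak Y^+$ is $Y_b\times\Gm^{|J|-1}\times B\Gm$, the middle factor being the formal monodromy.

\emph{Smoothness.} In terms of transition matrices, $\mathfrak Y^+$ is cut out by cocycle equations in a smooth $K^\circ$-scheme, modulo $\prod\G_\sigma$. The number of variables, minus the number of equations and the dimension of the group, is $-\sum_\sigma(-1)^{\dim\sigma}\dim\G_\sigma$. The diagonal entries contribute $-n\chi(C^\circ)$. Attribute each other entry to the vertex where it survives. Then $v$ contributes the length of its braid minus $n(n-1)$, which is $d_v$. By Riemann--Hurwitz,
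$$-n\chi(C^\circ)+\sum_vd_v=2g(b)+2\delta+|J|-2 .$$
This is the dimension of the smooth special fiber found above. So $\mathfrak Y^+$ is smooth along it, by the Jacobian criterion. In particular it is flat there, so the normalized formal monodromy takes values in $\T$. It is a smooth map on the special fiber, and the lemma follows.
\end{proof}

Since $Y_b$ is affine and $\mathfrak Y$ is smooth, the map from $Y_b$ to the special fiber lifts to the formal completion $\widehat Y_b$ of $(Y_b)_{K^\circ}$. By Hensel's lemma the lift is a bijection on isomorphism classes of $K'^\circ$-points. We obtain an analytic map $\widehat Y_{b,\eta}\to X^{\an}$ with image $V_b$.

By Lemma~\ref{lem:unique} this map is injective on $K'$-points for every $K'$. So each non-empty fiber is geometrically a single point. As the characteristic is $0$ and the source is compact, the map is a homeomorphism onto $V_b$ and preserves completed residue fields. Injectivity also gives $2g(b)+2\delta\leq2r$. This proves Theorem~\ref{thm:fibers}(1).

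\subsection{Properness}

Let $\Gamma\subset X^{\hyb}\times\B$ be the union of $\V$ and the graphs of the maps $h\circ\psi_R^{-1}$, $R\in I$.

\begin{lem}\label{lem:limit}
The projection $\Gamma\to\bar I\times\B$ is proper.
\end{lem}

\begin{proof}
Over $I$ this is the properness of $h$. Take a family $(x_i,b_i)$ in $\Gamma$, and an ultrafilter on the index set along which its image converges to $(\omega,b)$. We must find a limit in $V_b$.

Each $x_i$ is defined either over an extension of $K$, where it has a $b_i$-norm, or over $(\C,|\cdot|^{1/R_i})$, where we take the $R_i$-th root of the harmonic metric. Let $K'$ be the metric ultraproduct of these valued fields. It is a complete extension of $K$. Choose orthonormal frames at a base point. By (a) and (H2), the norms are uniformly Lipschitz on compact subsets of $C^\circ$. So the local systems, the flags and the norms converge over $K'$. The limit satisfies (a) and (b); in the complex case this is Lemma~\ref{lem:WKB}.

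The position of two adjacent flags can only drop in the limit. But (a) and (b) show that their reductions at the initial point of a bigon are in the prescribed position. So it does not drop. Hence the limit is a point of $X(K')$ with a $b$-norm.
\end{proof}

\begin{lem}\label{lem:proper}
Let $Q\subset X^{\an}$ be compact. Then the set of $b$ with $V_b\cap Q\neq\emptyset$ is bounded. The bound is uniform if the $\re\nu_j$ vary in a bounded set.
\end{lem}

\begin{proof}
The points of $Q$ are represented by uniformly bounded monodromy and Stokes matrices with uniformly bounded inverses. We take these in bases that diagonalize the formal monodromy. On each sector define a norm by $\|e_j\|=\exp(-\re(q_j+\nu_j\log z_j))$, with $(e_j)$ an orthogonal basis that splits the flags. Arrange that the overlaps contain no Stokes direction. For $t\geq t_0$, with $t_0$ uniform, the transition matrices are isometries, so these norms glue.

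Cover the rest of $C$ by finitely many discs carrying flat norms. We obtain norms $k_\iota$ on a fixed finite cover, at uniformly bounded distance from one another on the overlaps.

Given a $b$-norm, let $u^j_\iota$ be the logarithm of the norm of the identity of $\Lambda^jV$, from $k_\iota$ to the $b$-norm. It is subharmonic. It is bounded near $D$, as in Lemma~\ref{lem:unique}, so it extends subharmonically over $D$. The differences $u^j_\iota-u^j_{\iota'}$ are uniformly bounded. Hence, for suitable fixed cut-off functions $\chi_\iota$, the function $u^j=\max_\iota(u^j_\iota+\chi_\iota)$ on $C$ has Laplacian bounded below by a uniform constant. It follows that $u^j-\sup u^j$ is bounded in $L^1$. On a fixed disc inside a chart where $k_\iota$ is flat, $du^j_\iota$ is therefore bounded in $L^1$.

Let $z$ be an ordinary point of this disc where all the $u^j_\iota$ are differentiable. Choose a flat basis $(v_j)$ that is orthonormal for $k_\iota$ and orthogonal at $z$, with decreasing norms. Then $\log\|v_1\wedge\dots\wedge v_j\|\leq u^j_\iota$, with equality at $z$.

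The flag of the $v_j$ reduces to a flag in $\bar V_z$. This flag has non-zero Pl\"ucker coordinates along some nested chain $S_1\subset\dots\subset S_n$ of index sets. So, up to a constant, $\sum_{i\in S_j}f_i$ touches $u^j_\iota$ from below at $z$. Consequently the differences $du^j_\iota-du^{j-1}_\iota$ at $z$ are the $df_i$, in some order. Thus $\sum|\theta_i|$ is bounded in $L^1$ on the disc. The mean value inequality now bounds the coefficients of $b$.
\end{proof}

Lemmas~\ref{lem:limit} and~\ref{lem:proper} complete the proof of Theorem~\ref{thm:fibers}.

\section{Matching the filtrations}\label{sec:match}

By \eqref{eq:flag} and \eqref{eq:W}, each filtration is the kernel on cohomology of a map of perfect complexes of abelian groups, tensored with $A$. Kernels commute with inverse limits, and $\widehat\Z$ is faithfully flat over $\Z$. So it is enough to prove Theorem~\ref{thm:PW} for $A=\Z/N$, which we now assume. The statement for a field follows by flat base change from $\Z$ or $\Z/p$.

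\subsection{Specialization}

\begin{lem}\label{lem:hybrid}
There is a complex $\mathcal E$ of sheaves of rings on $X^{\hyb}$ that restricts to $A$ on every $X_R$ and to $R\epsilon_*A$ on $X^{\an}$. The \'etale cohomology of $X$, with supports in any closed subscheme, maps to the cohomology of $\mathcal E$ compatibly with these restrictions.
\end{lem}

\begin{proof}
Let $X'\to X$ be affine and \'etale. Let $x'\in X'^{\hyb}$ have the same completed residue field as its image $x$. We claim that $x'$ extends, uniquely near $x$, to a continuous section that preserves completed residue fields. This is clear at complex points.

At a point of $X^{\an}$, write $X'$ locally by one equation, and approximate its simple root by a rational function. After an affine change of variable the equation reads $p_0+y+\sum_{i\geq2}p_iy^i=0$, where $|y(x')|<1$ and all $|p_i(x)|<1$. On a hybrid neighbourhood of $x$ there is exactly one root with $|y|<1$. It is the uniform limit of the evident iteration, which proves the claim.

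For an open set $U$, the pairs formed by $X'$ and such a section over $U$ make up a cofiltered category. Let $\mathcal E$ be the sheafification of $U\mapsto\varinjlim R\Gamma_{\et}(X',A)$. By the claim, its stalk at $x$ is the cohomology of a henselian local ring. The residue field is the algebraic closure in $\mathcal H(x)$ of the residue field of $X$. By Krasner's lemma it has the same absolute Galois group as $\mathcal H(x)$. So the natural maps from $\mathcal E|_{X_R}$ to $A$ and from $\mathcal E|_{X^{\an}}$ to $R\epsilon_*A$ are isomorphisms. Taking $X'=X$ gives the last assertion.
\end{proof}

Let $p\colon\V\to X^{\an}$ and $q\colon\V\to\B$ be the projections. Pull $\mathcal E$ back to $\Gamma$ and push it forward to $\bar I\times\B$. By Lemma~\ref{lem:limit} and proper base change, the result restricts to $Rh_*A$ over each $R\in I$, and to $Rq_*p^*R\epsilon_*A$ over $\omega$.

Let $i$ and $\jmath$ be the inclusions of $\{\omega\}\times\B$ and $I\times\B$. Apply $i^*R\jmath_*$ to the constant family $Rh_*A$. The result is $Rh_*A$ again, because this complex is constructible and a finite group equals its ultrapower. So adjunction gives a multiplicative morphism
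\begin{equation}\label{eq:sp}
Rq_*p^*R\epsilon_*A\longrightarrow Rh_*A .
\end{equation}
Since $p$ is proper, it induces maps
$$\spe\colon H^*(X_K,A)\to H^*(\MD,A),\qquad\spe\colon H^*_c(X_K,A)\to H^*_c(\MD,A),$$
compatible with cup products.

\begin{lem}\label{lem:sp}
On ordinary cohomology, $\spe$ is an isomorphism that carries $W$ to $\psi^*W$. It is also an isomorphism on $H^{4r}_c$.
\end{lem}

\begin{proof}
Let $\O_\omega$ be the limit of the factors of $\O$ indexed by the sets in $\omega$. It is a valuation ring of the ultrapower of $\C$, with residue field $K$, so it is strictly henselian. By Lemma~\ref{lem:cells}, every class $v$ on $X_K$ therefore extends to $X$ after we restrict to a set in $\omega$. Its restriction $v_R$ to $X_R$ is obtained by parallel transport in $R^*\pi_*A$ over $\T^\circ$, and this respects $W$.

By Lemma~\ref{lem:hybrid}, $\spe(v)=\psi_R^*v_R$ for $\omega$-almost all $R$. This can be checked over a closed ball in $\B$ large enough to carry the cohomology of $\MD$. By Lemma~\ref{lem:cont} and the remark after Lemma~\ref{lem:cells}, $\psi_R^*W=\psi^*W$ for large $R$.

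Now fix $x\in\MD$. By Lemma~\ref{lem:limit}, the points $\psi_R(x)$ define a section of $X$ over $\O_\omega$. Its cycle class restricts to the class of a point on every fiber. As the $\psi_R$ are homeomorphisms, $\spe$ takes the class of a point to the class of $x$, up to sign.
\end{proof}

\subsection{Generic residues}\label{ssec:generic}

Put $\mathcal W_k=Rq_*p^*\tau_{\leq k}R\epsilon_*A$. Its stalk at $b$ is $R\Gamma(V_b,\tau_{\leq k}R\epsilon_*A)$. By Theorem~\ref{thm:fibers}(1) and Proposition~\ref{prop:affinoid}, this stalk has no cohomology above degree $k+r-g(b)$. By Proposition~\ref{prop:Dol}(2), the morphism $\mathcal W_k\to Rh_*A$ induced by \eqref{eq:sp} factors as
\begin{equation}\label{eq:factor}
\mathcal W_k\longrightarrow\ptau_{\leq k+r}Rh_*A\longrightarrow Rh_*A .
\end{equation}
Together with Proposition~\ref{prop:Betti}, this gives
$$\spe(W_{2k+1}H^d)\subset\spe(L_kH^d)\subset P_kH^d .$$

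Conversely, suppose that $\spe(v)\in P_kH^d$, and let $w\in L_{2r-k-1}H^{4r-d}_c$. By \eqref{eq:factor}, $\spe(w)$ comes from $H_c^{4r-d}(\B,\ptau_{\leq3r-k-1}Rh_*A)$. Proposition~\ref{prop:Dol}(1) gives $\spe(vw)=\spe(v)\spe(w)=0$. By Lemma~\ref{lem:sp}, $vw=0$. So $v\in W_{2k}$ by Proposition~\ref{prop:Betti}. In view of Lemma~\ref{lem:sp}, this proves Theorem~\ref{thm:PW}(1).

The argument gives slightly more. There are only finitely many classes $w$, so their lifts are supported in one compact set $Q\subset X^{\an}$. Let $U$ be an open ball containing $q(p^{-1}Q)$. Then the converse uses only the restriction of $\spe(v)$ to $h^{-1}(U)$. Thus
\begin{equation}\label{eq:ball}
\text{a class whose restriction comes from }H^d(U,\ptau_{\leq k+r}Rh_*A)\text{ lies in }P_kH^d .
\end{equation}

\subsection{Arbitrary residues}\label{ssec:special}

We now drop Condition~\ref{cond:nu}. Choose $\eta\in\R^J$ with distinct entries and sum zero, such that no proper non-empty subsum vanishes. Let $h_s\colon\mathcal M_s\to\B_s$ be the Hitchin system with residues $\nu+s\eta$ and unchanged weights. All the $\B_s$ lie in one vector space. For small real $s>0$, Condition~\ref{cond:nu} and \eqref{eq:real} hold, while $\MB$ and $X_K$ do not depend on $s$.

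For such $s$ the filtered groups $H^*(\mathcal M_s,A)$ are constant, by constructibility. The family is smooth, so compact subsets of $\mathcal M_0$ can be moved into nearby fibers. This defines the specialization map $\sigma\colon H^*(\mathcal M_s,A)\to H^*(\mathcal M_0,A)$.

By smoothness and properness, the nearby cycles of the complexes $Rh_{s*}A$ are $Rh_{0*}A$. The nearby cycle functor commutes with perverse truncation. So for every closed ball $\bar U$ and all sufficiently small $s>0$,
$$H^d(\bar U,\ptau_{\leq k+r}Rh_{s*}A)=H^d(\bar U,\ptau_{\leq k+r}Rh_{0*}A).$$
Taking $U$ large shows that $\sigma$ preserves $P$.

By Lemma~\ref{lem:proper}, one ball $U$ satisfies \eqref{eq:ball} for all small $s>0$. Hence $\sigma(v)\in P_k$ implies $v\in P_k$. For very negative $k$ this shows that $\sigma$ is injective. Both $\mathcal M_s$ and $\mathcal M_0$ are homeomorphic to $\MB$, by \cite{BB}, applied equivariantly on a cyclic cover in the twisted case. So the source and target of $\sigma$ are finite groups of the same order, and $\sigma$ is a filtered isomorphism. Composing it with the isomorphism of part (1) for $\mathcal M_s$ proves Theorem~\ref{thm:PW}(2).

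\end{document}
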